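\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde\gamma}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Differentiable fibrations with non-smoothable fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
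We study the differentiability of topological fibre bundles $p:W\to\Sph^1$ whose total space is a closed smooth $5$-manifold. If $p$ is of class $C^{4,1}$, then Sard's theorem forces the fibre to be a smoothable $4$-manifold. We prove that every such bundle projection can be made of class $C^{3,\alpha}$, for all $\alpha<1$ at once, by a small homeomorphism of $W$. It follows that a closed connected $4$-manifold is the fibre of a $C^{3,\alpha}$ bundle projection if and only if its Kirby--Siebenmann invariant vanishes. In particular, there is a circle-valued $C^3$ function on a closed smooth $5$-manifold all of whose level sets are homeomorphic to Freedman's non-smoothable manifold $E_8\#E_8$. The range of classes from $C^{3,1}$ to $C^{4,\alpha}$ remains undecided.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{bundle projection} we mean a continuous mapping $p:W\to B$ between smooth manifolds which is locally trivial in the topological sense and whose fibre is a closed topological manifold. No condition is placed on the rank of the derivative. For example, $t\mapsto t^3$ is a smooth bundle projection of $\R$ onto itself.

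If $M$ is the fibre of a bundle projection, then $M\times\R^k$ is an open subset of $W$, so it is smoothable. When $\dim M\neq4$, this implies that $M$ is smoothable \cite{KS}. Dimension four is different, by the work of Kirby and Siebenmann \cite{KS}, Freedman \cite{Fr} and Donaldson \cite{Do}.

\begin{theorem}
\label{T1}
A closed connected $4$-manifold $M$ is the fibre of a bundle projection if and only if its Kirby--Siebenmann invariant $\ks(M)$ is zero, and in that case $M\times\Sph^1$ is smoothable. There is a closed simply connected $4$-manifold $E_8\#E_8$ with $\ks=0$ such that no smooth closed $4$-manifold is homotopy equivalent to it.
\end{theorem}

Enough differentiability removes this phenomenon. The preimage of a regular value is a smooth manifold, so Sard's theorem, in the sharp form due to Bates \cite{Ba}, gives the following.

\begin{theorem}
\label{T2}
If $W$ is a smooth $5$-manifold and $p:W\to\Sph^1$ is a bundle projection of class $C^{4,1}$, then the fibre of $p$ is smoothable.
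\end{theorem}

Scharlemann and Siebenmann \cite{SS} used Sard's theorem to similar effect. They showed that in dimensions other than four a $C^\infty$ homeomorphism between manifolds without boundary is isotopic to a PL homeomorphism, however degenerate its derivative may be. For fibering of $5$-manifolds in the smooth and topological categories, see \cite{We}.

Sard's theorem is known to fail for mappings with too few derivatives. The classical examples are due to Whitney \cite{Wh} and Kaufman \cite{Ka}, and homotopically non-trivial ones were found in \cite{GHP}. Examples whose level sets are not manifolds appear in \cite{ABC} and, for monotone Lipschitz functions, in \cite{Zh}. None of these addresses the case in which all level sets are manifolds and form a bundle.

This leaves the question of \emph{where, between continuity and $C^{4,1}$, differentiability begins to restrict the fibre}. We have not seen the question stated in print, and we know of no earlier result in this range, even for Lipschitz or $C^1$ mappings. We show that the first three derivatives restrict nothing.

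\begin{theorem}
\label{T3}
Let $W$ be a closed smooth $5$-manifold and let $p:W\to\Sph^1$ be a bundle projection. Then there are homeomorphisms $\Psi:W\to W$, arbitrarily close to the identity, such that $p\circ\Psi$ is of class $C^{3,\alpha}$ for every $0<\alpha<1$.
\end{theorem}

\begin{corollary}
\label{C4}
Let $0<\alpha<1$.
\begin{itemize}
\item[a)] A closed connected $4$-manifold $M$ is the fibre of a bundle projection of class $C^{3,\alpha}$ if and only if $\ks(M)=0$.
\item[b)] Every smoothing of $(E_8\#E_8)\times\Sph^1$ admits a bundle projection onto $\Sph^1$ of class $C^{3,\alpha}$, and admits none of class $C^{4,1}$.
\end{itemize}
\end{corollary}

Thus a global invariant of $W$, detected by gauge theory, limits the local regularity of its fibrations, but only beyond the third derivative.

\begin{remark}
We do not determine the optimal class. Whether a non-smoothable fibre can occur in $C^{3,1}$, or in $C^{4,\alpha}$ with $\alpha<1$, remains open. Remark~\ref{R:limit} explains why our construction stops where it does.
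\end{remark}

The proof follows Whitney's scheme: the function is a sum of rescaled copies of finitely many models, placed on a Cantor-like hierarchy of blocks. The difficulty is that no single model can be used forever. The fibre can be smoothed away from one point, but near that point its smooth structure becomes more complicated, at a rate over which we have no control. We overcome this with a \emph{waiting step}. It replaces a block by $m^4$ copies of the same block, and it distorts each copy by a factor of order $m$ only. Repeating it makes the function so flat on the blocks that the passage to the next, more complicated, model costs almost nothing.

Section~\ref{S:smooth} recalls smoothing theory in dimension five. In Section~\ref{S:cores} we use the theorems of Casson and Freedman to enclose the singular point in small neighborhoods with the homotopy type of a graph. Section~\ref{S:pack} contains the Euclidean packing argument, and Section~\ref{S:blocks} the waiting step. In Section~\ref{S:ramps} we carry out the iteration, and in Section~\ref{S:proof} we prove Theorem~\ref{T3} and Corollary~\ref{C4}.

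\subsection{Notation}
Smooth means $C^\infty$, and a \emph{smoothing} is a smooth structure on a topological manifold. If $h$ is a homeomorphism, then $h^*\Sigma$ is the smoothing of the domain for which $h$ is a diffeomorphism onto $\Sigma$. Composition is often written as juxtaposition. On a product $M\times\R$ with points $(x,t)$, a mapping $S$ of intervals also stands for $\id\times S$, and a mapping $\kappa$ of $M$ also stands for $\kappa\times\id$.

For a smooth mapping $\psi$ defined on an open subset of $\R^5$ we put
$$
\langle\psi\rangle=\max\Big\{1,\ \max_{1\le k\le4}\|D^k\psi\|_\infty^{1/k}\Big\}.
$$
Fa\`a di Bruno's formula has $1,2,5,15$ terms in orders $1,2,3,4$, so
\begin{equation}
\label{chain}
\langle\psi_1\psi_2\rangle\le2\langle\psi_1\rangle\langle\psi_2\rangle,
\qquad
\|D^k(w\psi)\|_\infty\le15\|w\|_{C^4}\langle\psi\rangle^k\quad(0\le k\le4).
\end{equation}
For $3<r<4$, the norm of $C^{3,r-3}(\R^5)$ is denoted by $\|\cdot\|_r$. By interpolation, if $L\ge1$ and $v\in C^\infty(\R^5)$, then
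\begin{equation}
\label{interp}
\|D^kv\|_\infty\le\mu L^k\ \text{ for }0\le k\le4
\quad\Longrightarrow\quad
\|v\|_r\le C\mu L^r,
\end{equation}
where $C$ is an absolute constant.

\section{Smoothings of $5$-manifolds}
\label{S:smooth}

Let $X$ be a manifold without boundary and let $A\subset X$ be closed. Smoothings $\Sigma_0,\Sigma_1$ of $X$ are \emph{concordant relative to $A$} if some smoothing of $X\times[0,1]$ restricts to them at the two ends and equals $\Sigma_0\times[0,1]$ near $A\times[0,1]$. This is an equivalence relation. The next lemma combines the concordance-implies-isotopy theorem \cite[Essay~I, \S4]{KS} with the classification theorem \cite[Essay~IV]{KS}.

\begin{lemma}
\label{L:KS}
Let $X$ be a $5$-manifold without boundary, equipped with a metric.
\begin{itemize}
\item[a)] Let $A,B\subset X$ be closed, let $O\supset B$ be open, and let $\eta:X\to(0,\infty)$ be continuous. If $\Sigma_0,\Sigma_1$ are concordant relative to $A$, then there is a homeomorphism $k$ of $X$ with $k^*\Sigma_1=\Sigma_0$ near $B$, which is the identity near $A$ and outside $O$, and which moves each point $z$ by less than $\eta(z)$.
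\item[b)] If $O\subset X$ is open and the inclusion is a homotopy equivalence, then two smoothings of $X$ that are concordant on $O$ are concordant. Any two smoothings of $\R^5$ are concordant.
\end{itemize}
\end{lemma}

\begin{remark}
\label{R:ext}
If $X$ is open in a metric space $X'$, we can take $\eta\le\frac12\dist(\cdot,X'\setminus X)$ in a). Then $k$ extends by the identity to a homeomorphism of $X'$.
\end{remark}

Most of our concordances come from stretching an interval. Let $V$ be a $4$-manifold without boundary, $A\subset V$ a closed set and $J$ an open interval. A smoothing of $V\times J$ is \emph{a product near $A$} if, for some open $O\supset A$, its restriction to $O\times J$ is the product of a smoothing of $O$ with $J$.

\begin{lemma}
\label{L:stretch}
\begin{itemize}
\item[a)] Let a smoothing $\Sigma$ of $V\times J$ be a product near $A$. If $\sigma_0,\sigma_1:J'\to J$ are smooth with positive derivative, then $\sigma_0^*\Sigma$ and $\sigma_1^*\Sigma$ are concordant relative to $A\times J'$.
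\item[b)] If two smoothings of $V\times\R$ are products near $A$ and agree over some open interval, then they are concordant relative to $A\times\R$.
\end{itemize}
\end{lemma}

\begin{proof}
For a), pull back $\Sigma\times[0,1]$ by the open embedding
$$
(x,t,s)\mapsto\big(x,(1-s)\sigma_0(t)+s\sigma_1(t),s\big).
$$
For b), let $\sigma$ be an increasing diffeomorphism of $\R$ onto an interval over which the smoothings agree. By a), both are concordant to their common pull-back under $\sigma$.
\end{proof}

\section{Cores}
\label{S:cores}

Let $Q$ denote $\Sph^2\times\Sph^2$ with an open ball removed. We need three known facts about $4$-manifolds.

\begin{lemma}
\label{L:four}
\begin{itemize}
\item[a)] If $V$ is a connected non-compact $4$-manifold without boundary, then every smoothing of $V\times\R$ is concordant to the product of a smoothing of $V$ with $\R$.
\item[b)] If $\Delta$ is a compact connected $4$-manifold with $\ks(\Delta)=0$ relative to the boundary, then for some $k$ the connected sum $\Delta\#k(\Sph^2\times\Sph^2)$ has a smoothing that extends a given smoothing of $\partial\Delta$.
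\item[c)] For every smoothing of $\inte Q$ there is a compact smooth $4$-dimensional submanifold $Z\subset\inte Q$, homotopy equivalent to $\Sph^2\vee\Sph^2\vee\Sph^1\vee\dots\vee\Sph^1$, whose interior contains a topological copy of $Q$ with bicollared boundary.
\end{itemize}
\end{lemma}

\begin{proof}
For a) see \cite{LT} and \cite[\S8.7]{FQ}, and for b) see \cite[\S8.6]{FQ}.

In c), the manifold $\inte Q$ is simply connected and has hyperbolic intersection form. By Casson's embedding theorem \cite{Ca}, \cite[\S3]{Fr}, it contains a smooth ball with two Casson handles attached along the $0$-framed Hopf link. Let $Z$ be the union of the ball and the first six stages of both handles. Each of the two towers has the homotopy type of a graph, and its attaching circle is null-homotopic in it. This gives the homotopy type of $Z$. A tower of height six contains a topological $2$-handle with the same framed attaching circle \cite{Fr,GS}. The ball and these two $2$-handles form a copy of $Q$, which we shrink slightly.
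\end{proof}

Suppose that a compact orientable $4$-manifold $\Delta$ is homotopy equivalent to a connected graph. Duality in the universal cover gives $H_1(\tilde\Delta,\partial\tilde\Delta)\cong H^3(\Delta;\Z[\pi_1\Delta])=0$. Hence
\begin{equation}
\label{onto}
\partial\Delta\text{ is connected and }\pi_1(\partial\Delta)\to\pi_1(\Delta)\text{ is surjective.}
\end{equation}

\begin{lemma}
\label{L:graph}
Let $\Delta$ be a compact connected orientable $4$-manifold with $\ks(\Delta)=0$, and let $B\subset\inte\Delta$ be a closed ball with bicollared boundary. Then there is a compact $4$-manifold $\Delta'\subset\inte B$, homotopy equivalent to a connected graph, such that a given smoothing of $\partial\Delta$ extends to a smoothing of the manifold $\Delta\setminus\inte\Delta'$.
\end{lemma}

\begin{proof}
Take $k\ge1$ as in Lemma~\ref{L:four}~b). Form the connected sum by replacing disjoint balls $B_1,\dots,B_k\subset\inte B$ with copies $Q_i$ of $Q$, and smooth it. Lemma~\ref{L:four}~c) provides smooth submanifolds $Z_i\subset\inte Q_i$ and copies $Q_i'\subset\inte Z_i$ of $Q$. Now replace each $Q_i'$ with a ball.

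This turns $Q_i$ into a contractible manifold bounded by $\Sph^3$. By \cite{Fr} it is homeomorphic to $B_i$ relative to the boundary, so we recover $\Delta$. It also turns $Z_i$ into a manifold $\Delta_i\subset\inte B_i$ with $Z_i=\Delta_i\#(\Sph^2\times\Sph^2)$. The complement of the interiors of the $\Delta_i$ is unchanged, so it is smooth.

The group $F=\pi_1(\Delta_i)=\pi_1(Z_i)$ is free. The universal covers of $\Delta_i$ and $Z_i$ have the same homology except in degree two, where
$$
\Z[F]^2\cong H_2(\tilde Z_i)\cong H_2(\tilde\Delta_i)\oplus\Z[F]^2 .
$$
A one-sided inverse of a square matrix over $\Z[F]$ is two-sided, as one checks in the finite quotients of $F$. Therefore $H_2(\tilde\Delta_i)=0$. Thus $\tilde\Delta_i$ is contractible, and $\Delta_i$ has the homotopy type of a graph.

By \eqref{onto}, the $\Delta_i$ do not separate $\inte B$. We obtain $\Delta'$ by joining them with $k-1$ smooth $1$-handles inside $\inte B$.
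\end{proof}

\begin{proposition}
\label{P:cores}
Let $M$ be a closed connected $4$-manifold and let $\Sigma$ be a smoothing of $M\times(0,1)$. There are a point $x_0\in M$ and a smoothing $\A$ of $M^\circ=M\setminus\{x_0\}$ such that
\begin{itemize}
\item[a)] on $M^\circ\times(0,1)$, the smoothing $\Sigma$ is concordant to $\A\times(0,1)$;
\item[b)] $x_0$ has arbitrarily small compact neighborhoods $\Delta$ that are homotopy equivalent to connected graphs and are bounded by $\A$-smooth hypersurfaces.
\end{itemize}
\end{proposition}

We call the neighborhoods in b) \emph{cores}.

\begin{proof}
Note that $\ks(M)=0$. Fix $x_1\in M$. By Lemma~\ref{L:four}~a), there is a smoothing $\A_0$ of $M\setminus\{x_1\}$ whose product with $(0,1)$ is concordant to $\Sigma$. Take a closed coordinate ball $B$ around $x_1$, and a compact connected neighborhood $\Delta_0\subset\inte B$ of $x_1$ with $\A_0$-smooth boundary. Keep $\A_0$ on $M\setminus\inte\Delta_0$.

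Suppose that $M\setminus\inte\Delta_j$ has been smoothed. Then $\ks(\Delta_j)=\ks(M)=0$. Lemma~\ref{L:graph} gives $\Delta_{j+1}\subset\inte\Delta_j$ of diameter less than $2^{-j}$, and extends the smoothing to $M\setminus\inte\Delta_{j+1}$. The sets $\Delta_j$ shrink to a point $x_0$, and we obtain a smoothing $\A$ satisfying b).

The smoothings $\A$ and $\A_0$ agree on $M\setminus B$, and the inclusion of this set in $M^\circ$ is a homotopy equivalence. So a) follows from Lemma~\ref{L:KS}~b).
\end{proof}

\section{Packing in Euclidean space}
\label{S:pack}

Let $\Y\subset\R^4$ be the set of points with at least two coordinates in $\frac12+\Z$. It is the two-dimensional complex dual to the edges of the unit lattice. We first move a block off $\Y\times\R$, and then pack many copies of it.

\subsection{Engulfing}
We use the engulfing theorem of Stallings \cite{St}, \cite[\S4.2]{Ru} in the following form. Let $Z$ be a PL $5$-manifold without boundary, and let $O\subset Z$ be open with $(Z,O)$ $2$-connected. Let $L\subset Z$ be a closed subpolyhedron of dimension at most two such that $L\setminus O$ is compact. Then a compactly supported isotopy of $Z$ moves $O$ onto a set containing $L$.

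\begin{lemma}
\label{L:engulf}
Let $\Delta\subset\R^4$ be a compact topological $4$-manifold homotopy equivalent to a connected graph, and let $\Delta'$ be obtained from $\Delta$ by removing a collar. Put
$$
Z=\inte\Delta\times(-1,2),\qquad Z'=\Delta'\times[-\tfrac12,\tfrac32].
$$
Then there is a compactly supported diffeomorphism $\chi$ of the open set $Z\subset\R^5$ such that $\chi(Z')$ is disjoint from $\Y\times\R$.
\end{lemma}

\begin{proof}
The argument is the double engulfing of \cite{St}. By general position, there is a finite PL graph in $Z$, disjoint from the three-dimensional polyhedron $\Y\times\R$, whose inclusion is a homotopy equivalence. Let $O$ be an open regular neighborhood of this graph, still disjoint from $\Y\times\R$. The pair $(Z,O)$ is $2$-connected.

The set $Z\setminus Z'$ is homotopy equivalent to $\partial Z'$, which is the double of $\Delta'$. By \eqref{onto} and van Kampen's theorem, it is connected and its fundamental group maps isomorphically onto $\pi_1(Z)$. Since $\pi_2(Z)=0$, the pair $(Z,Z\setminus Z')$ is $2$-connected too.

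Triangulate $Z$. Let $L$ be the $2$-skeleton, and let $L^*$ be the dual complex, which also has dimension two. Engulfing $L^*$ by $Z\setminus Z'$, we find $h_1$ with $h_1(Z')\cap L^*=\varnothing$. Let $L_0$ be the $2$-skeleton of a finite subcomplex containing $h_1(Z')$. Engulfing $L_0$ by $O$, we find $h_3$ with $h_3(L_0)\subset O$. Pushing along the segments that join $L^*$ to $L$, we find $h_2$ that moves $h_1(Z')$ into the neighborhood $h_3^{-1}(O)$ of $L_0$. Thus $h=h_3h_2h_1$ maps $Z'$ into $O$, and it is the end of a compactly supported isotopy.

This isotopy gives a concordance, relative to a closed set with relatively compact complement, between the standard smoothing of $Z$ and its pull-back under $h$. By Lemma~\ref{L:KS}~a), there is a small homeomorphism $k$ such that $\chi=hk$ is a compactly supported diffeomorphism. If $k$ is small enough, then $\chi(Z')\subset O$.
\end{proof}

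\subsection{Thick stacks}
A stack of $m^4$ horizontal slabs has layers of thickness $m^{-4}$. The next lemma rearranges it so that the layers have thickness of order $1/m$. We move different layers close to different translates of the lattice edges, so that few of them lie over any one point. The use of translates with bounded overlap goes back to Kolmogorov and Ostrand, see \cite{Os}.

\begin{lemma}
\label{L:pack}
Let $\Omega\subset\R^4$ be open, and let $K\subset\Omega\setminus\Y$ be compact with $\dist(K,\R^4\setminus\Omega)>3$. There is a constant $c$ with the following property. Let $m\ge2$ and $N=m^4$. Let $S_1,\dots,S_N$ be increasing affine functions such that the intervals $S_i([-1,2])$ are disjoint, lie in $(\frac14,\frac34)$, and are listed in increasing order. Then there are a compactly supported diffeomorphism $\Phi$ of $\Omega\times(\frac14,\frac34)$ and diffeomorphisms $T_i$ of $\R^5$ such that
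$$
\Phi S_i=T_i\ \text{ on }K\times[-1,2],\qquad \|DT_i\|_\infty\le c,\qquad\langle T_i^{-1}\rangle\le cm .
$$
\end{lemma}

\begin{proof}
Below, $c$ denotes constants that do not depend on $m$. By compactness, there is $0<\delta<\frac12$ such that every $x\in K$ has at least three coordinates within distance $\frac12-\delta$ of $\Z$.

Fix a smooth, odd, non-decreasing function $\beta$ with $\beta(s)=\frac12$ for $s\ge1$. Define
$$
\zeta(s)=\delta s+(1-\delta)\beta(4ms)\quad\text{for }|s|\le\tfrac12,
\qquad \zeta(s+1)=\zeta(s)+1 .
$$
Then $\zeta$ is a diffeomorphism of $\R$ that fixes $\frac12\Z$, with $\zeta'\ge\delta$ and $|\zeta^{(k)}|\le cm^k$ for $1\le k\le4$. Its inverse maps $[-\frac12+\delta,\frac12-\delta]$ into $[-\frac1{4m},\frac1{4m}]$.

For $a\in\{0,\dots,m-1\}^3$ let $v_a=\frac1m(a_1,a_2,a_3,a_4)$, where $a_4\in\{0,\dots,m-1\}$ is congruent to $a_1+a_2+a_3$ modulo $m$. Any three coordinates of $v_a$ determine $a$. Put
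$$
\Xi_a(x)=v_a+\big(\zeta^{-1}(x_1),\dots,\zeta^{-1}(x_4)\big).
$$
Then $|\Xi_a(x)-x|\le3$, $\|D\Xi_a\|_\infty\le c$, and $\|D^k\Xi_a^{-1}\|_\infty\le cm^k$ for $1\le k\le4$.

Let $b:\R\to[0,1]$ be smooth and $1$-periodic, equal to $1$ within distance $\frac1{4m}$ of $\Z$, supported within distance $\frac1{3m}$ of $\Z$, and satisfying $|b^{(k)}|\le cm^k$ for $k\le4$. Order the indices $a$ in any way, and define
$$
b_a(y)=\sum_{l=1}^4\prod_{l'\ne l}b\big(y_{l'}-(v_a)_{l'}\big),
\qquad
\lambda_a=\sum_{a'<a}b_{a'} .
$$
We have $b_a\ge1$ on $\Xi_a(K)$. For fixed $l$, the products belonging to different indices $a$ have disjoint supports. Consequently
$$
0\le\lambda_a\le4,\qquad\|D^k\lambda_a\|_\infty\le cm^k\quad(k\le4).
$$

Identify $1,\dots,N$ with the pairs $i=(\nu,a)$, $0\le\nu<m$, in lexicographic order. Set
$$
T_i(x,t)=\Big(y,\ \frac14+\frac1{12m}\Big(6\nu+\lambda_a(y)+\frac{t+2}5\Big)\Big),
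\qquad y=\Xi_a(x).
$$
This is a diffeomorphism of $\R^5$ with $\|DT_i\|_\infty\le c$. Its inverse is
$$
T_i^{-1}(y,s)=\big(\Xi_a^{-1}(y),\ 60m(s-\tfrac14)-30\nu-5\lambda_a(y)-2\big),
$$
so $\langle T_i^{-1}\rangle\le cm$.

The sets $T_i(K\times[-1,2])$ lie in $\Omega\times(\frac14,\frac34)$. On every vertical line they are disjoint and appear in the order of their indices. This is clear for different values of $\nu$. For equal $\nu$ and $a<a'$, it follows from $\lambda_{a'}\ge\lambda_a+1$ on $\Xi_a(K)$.

Now deform the embeddings $S_i$ of $K\times[-1,2]$ in two stages. First interpolate linearly between $x$ and $\Xi_a(x)$, keeping the height $S_i(t)$. Each coordinate changes through increasing diffeomorphisms, and the layers stay at different heights. Then interpolate linearly between the height $S_i(t)$ and the last coordinate of $T_i$. The order on vertical lines is preserved. During both stages the mappings are local diffeomorphisms, they are jointly injective on the compact sets, and their images stay in $\Omega\times(\frac14,\frac34)$. The isotopy extension theorem \cite[Chapter~8]{Hi} gives $\Phi$.
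\end{proof}

\section{Blocks and their refinements}
\label{S:blocks}

In this section and the next, $M$, $x_0$ and $\A$ are as in Proposition~\ref{P:cores}. We fix a topological chart $U\cong\R^4$ around $x_0$ and use only cores contained in $U$. The chart defines a Euclidean smoothing $\E$ of $U\times\R$.

A smoothing of $X=M\times\R$ is \emph{split over} an open set $G\subset\R$ if it equals $\A\times G$ on $M^\circ\times G$. We fix a smoothing $\Sigma$ of $X$ that is split over $\R$. By Lemma~\ref{L:KS}, $(U\times\R,\Sigma)$ is diffeomorphic to $\R^5$, and we fix such an identification. Unless stated otherwise, smoothness refers to $\Sigma$, and derivatives are taken in these coordinates. The function $t$ need not be smooth on the line $\{x_0\}\times\R$.

\subsection{Definitions}
A \emph{block} is a set $P=\Delta\times I$, where $\Delta$ is a core and $I$ is a compact interval. With each block we fix the following data.
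\begin{itemize}
\item A smooth collar $\partial\Delta\times[0,8]$ in $\Delta\setminus\{x_0\}$. We write $\Delta^s$ for $\Delta$ with $\partial\Delta\times[0,s)$ removed.
\item A function $\rho:M\to[0,1]$, smooth on $M^\circ$, supported in $\inte\Delta$, and equal to $1$ on $\Delta^1$.
\item A smooth non-decreasing function $\gamma(t)$, equal to $0$ near $(-\infty,\min I]$ and to $1$ near $[\max I,\infty)$. We regard it as a function on $X$.
\item A \emph{smooth} function $\tg:X\to[0,1]$ that equals $\gamma$ outside a compact subset of $\inte P$.
\end{itemize}

Let $P'=\Delta'\times I'$ be a block with functions $\gamma'$ and $\tg'$. Consider embeddings
$$
\iota_i=\kappa\times S_i:P'\to\Delta^1\times\inte I,\qquad i=1,\dots,N.
$$
Here $\kappa$ is a diffeomorphism of $M^\circ$ that is the identity near $x_0$, extended by $\kappa(x_0)=x_0$. The $S_i$ are increasing affine functions such that the intervals $S_i(I')$ are disjoint. Define
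$$
\gamma_*=(1-\rho)\gamma+\frac{\rho}N\sum_{i=1}^N\gamma'S_i^{-1},
\qquad
\tg_*=\gamma_*+\frac1N\sum_{i=1}^N(\tg'-\gamma')\iota_i^{-1},
$$
where the terms of the last sum are extended by zero. The function $\gamma_*$ is non-decreasing in $t$ and takes values in $[0,1]$. Both $\gamma_*$ and $\tg_*$ equal $\gamma$ outside a compact subset of $\inte P$. Moreover $\gamma_*\iota_i-\gamma'/N$ is constant on $P'$.

A \emph{refinement of $P$ by $N$ copies of $P'$} consists of such embeddings $\iota_i$ and a homeomorphism $H$ of $X$, compactly supported in $\inte P$, with the following properties.
\begin{itemize}
\item[(R1)] Each $\phi_i=H\iota_i$ is a smooth embedding of a neighborhood of $P'$.
\item[(R2)] $H^*\Sigma$ is split over the complement of a finite set.
\item[(R3)] $\tg_*H^{-1}$ is smooth.
\end{itemize}
The norms of $\phi_i$ and $\phi_i^{-1}$ are taken on $\inte P'$ and on its image.

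\subsection{The waiting step}
The point of the next lemma is that $c$ does not depend on $m$. We need no estimate for $H$ outside the copies of $P$.

\begin{lemma}
\label{L:wait}
For every block $P$ there is $c\ge1$ such that, for every $m\ge2$, the block $P$ has a refinement by $m^4$ copies of itself with
$$
\|D\phi_i\|_\infty\le c,\qquad\langle\phi_i^{-1}\rangle\le cm,\qquad \kappa=\id\text{ on }\Delta^7 .
$$
\end{lemma}

\begin{proof}
After an affine change of $t$ we may assume that $I=[0,1]$. Rescale the chart $U$ so that $\dist(\Delta^4,U\setminus\inte\Delta^3)>3$. Put
$$
A=M\setminus\inte\Delta^2,\qquad Z'=\Delta^5\times[-\tfrac12,\tfrac32].
$$

\smallskip
\emph{Step 1: choices that do not depend on $m$.}
Using a bicollar of $\partial\Delta$, choose $\kappa$ with $\kappa(\Delta)=\Delta^6$ and $\kappa=\id$ on $\Delta^7$. Since $\Sigma$ is split, $\kappa$ is a diffeomorphism of $(X,\Sigma)$.

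The smoothings $\E$ and $\Sigma$ of $U\times\R$ are concordant. By Lemma~\ref{L:KS}, there is a homeomorphism $\Theta$ of $X$, compactly supported in $\inte\Delta^2\times(0,1)$, such that
$$
\Sigma_1:=\Theta^*\Sigma\quad\text{equals $\E$ near }\Delta^3\times[\tfrac14,\tfrac34].
$$
Thus $\Sigma_1$ is a product near $A$, and over $(\frac14,\frac34)$ it is a product near $A\cup\Delta^3$.

Let $\sigma:\R\to(\frac14,\frac34)$ be an increasing diffeomorphism, and put $\Sigma_2=\sigma^*\Sigma_1$. Then $\Sigma_2=\E$ near $\Delta^3\times\R$. Since $\Sigma_1=\Sigma$ for $t<0$, Lemma~\ref{L:stretch} shows that $\Sigma_2$, $\Sigma_1$ and $\Sigma$ are concordant relative to $A\times\R$. Hence there is a homeomorphism $\theta$, compactly supported in $\inte\Delta^2\times(-1,2)$, such that
$$
\theta^*\Sigma_2=\Sigma\ \text{ near }M\times[0,1],\qquad\theta(\Delta^6\times[0,1])\subset Z' .
$$
The inclusion holds because $\theta$ can be taken close to the identity.

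Lemma~\ref{L:engulf} gives a compactly supported $\E$-diffeomorphism $\chi$ of $\inte\Delta^4\times(-1,2)$ such that
$$
\chi(Z')\subset K\times[-1,2]
$$
for a compact set $K\subset\inte\Delta^4\setminus\Y$.

\smallskip
\emph{Step 2: inserting the copies.}
Let $N=m^4$. Choose disjoint open intervals $J_1,\dots,J_N\subset(\frac14,\frac34)$ in increasing order. Let $S_i$ be the increasing affine function that maps $(-2,3)$ onto $J_i$, and put
$$
I_i=S_i([0,1]),\qquad\iota_i=S_i\kappa,\qquad\Sigma^i=(S_i^{-1})^*\Sigma .
$$
Each $\Sigma^i$ is split over $\R$, and $\iota_i^*\Sigma^i=\Sigma$.

On $M\times J_i$, the smoothings $(S_i^{-1})^*\Sigma_2$ and $\Sigma_1$ are pull-backs of $\Sigma_1$ under two increasing embeddings $J_i\to(\frac14,\frac34)$. By Lemma~\ref{L:stretch}~a), they are concordant relative to $(A\cup\Delta^3)\times J_i$. So there is a homeomorphism $k_i$, compactly supported in $(\inte\Delta^2\setminus\Delta^3)\times J_i$, with
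$$
k_i^*\Sigma_1=(S_i^{-1})^*\Sigma_2\quad\text{near }M\times S_i([-1,2]).
$$
Let $H_1=k_iS_i\theta S_i^{-1}$ on each $M\times J_i$, and $H_1=\id$ elsewhere. Then $H_1^*\Sigma_1=\Sigma^i$ near $M\times I_i$. Since $k_i$ fixes $S_i(Z')$ pointwise, we also have $H_1\iota_i=S_i\theta\kappa$ on $P$.

\smallskip
\emph{Step 3: thickening the copies.}
Apply Lemma~\ref{L:pack} to $K$ and $\Omega=\inte\Delta^3$. Let $\Phi'$ be the composition of the mappings $S_i\chi S_i^{-1}$, followed by $\Phi$. It is a compactly supported $\E$-diffeomorphism of $\Omega\times(\frac14,\frac34)$, hence a diffeomorphism of $(X,\Sigma_1)$. It satisfies $\Phi'S_i=T_i\chi$ on $Z'$. The homeomorphism $H_2=\Theta\Phi'H_1$ is compactly supported in $\inte\Delta^2\times(0,1)$, and
\begin{equation}
\label{formula}
H_2^*\Sigma=\Sigma^i\ \text{ near }M\times I_i,
\qquad
H_2\iota_i=\Theta\,T_i\,(\chi\theta\kappa)\ \text{ on }P .
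\end{equation}
Near the compact set $P$, the mapping $\chi\theta\kappa$ is a diffeomorphism from $\Sigma$ to $\E$. Near the compact set $\Delta^3\times[\frac14,\frac34]$, the mapping $\Theta$ is a diffeomorphism from $\E$ to $\Sigma$. Neither depends on $m$. So the required bounds for $H_2\iota_i$ follow from Lemma~\ref{L:pack} and \eqref{chain}.

\smallskip
\emph{Step 4: the gaps.}
Choose disjoint compact intervals $I_i^+$, containing $I_i$ in their interiors, over which $H_2^*\Sigma=\Sigma^i$. Choose $\delta>0$ so small that the $I_i^+$ and the support of $H_2$ lie over $(\delta,1-\delta)$.

On $M^\circ\times\R$, the smoothings $H_2^*\Sigma$ and $\A\times\R$ are products near $A$ and agree for $t<0$. By Lemma~\ref{L:stretch}~b), they are concordant relative to $A\times\R$. Let $J$ be a component of $(\delta,1-\delta)\setminus\bigcup_iI_i^+$, and restrict the concordance to $M^\circ\times J$. Lemma~\ref{L:KS}~a) and Remark~\ref{R:ext} give a homeomorphism $k_J$ of $X$, supported in $\Delta^2\times\overline J$, such that $k_J^*H_2^*\Sigma$ is split over $J$.

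Let $H$ be the composition of all the $k_J$, followed by $H_2$. Then \eqref{formula} holds with $H$ in place of $H_2$, which gives (R1) and the bounds. Property (R2) holds as well, the exceptional set consisting of the endpoints of the intervals $J$.

For (R3), we must show that $\tg_*$ is $H^*\Sigma$-smooth near every point $(x,t)$. There are three cases.
\begin{itemize}
\item Suppose $t\in I_i$. Then $H^*\Sigma=\Sigma^i$ near $(x,t)$. If $x\neq x_0$, this is the product smoothing, for which $\tg_*$ is smooth. If $x=x_0$, then near this point $\tg_*$ differs from $\tg S_i^{-1}/N$ by a constant, so it is $\Sigma^i$-smooth.
\item Suppose $t\notin\bigcup_iI_i$ and $x\notin\Delta^2$. Near $(x,t)$ we have $H=\id$, and $\tg_*=\gamma_*$ is smooth.
\item Suppose $t\notin\bigcup_iI_i$ and $x\in\Delta^2$. Then $\tg_*$ is constant near $(x,t)$.\qedhere
\end{itemize}
\end{proof}

\begin{remark}
\label{R:limit}
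The copies of $P$ carry the same loops as $P$ itself, so in general they cannot be made small inside $P$. A bounded region of $\R^5$ holds only about $m^4$ disjoint tubes of unit length and thickness $1/m$. This is why our method gives fewer than four derivatives.
\end{remark}

\section{Differentiable ramps}
\label{S:ramps}

A \emph{ramp over} a compact interval $I$ is a continuous function $g:X\to[0,1]$ that is non-decreasing in $t$, equals $0$ for $t\le\min I$, and equals $1$ for $t\ge\max I$.

\begin{proposition}
\label{P:ramp}
Let $\Sigma$ be split over $\R$, and let $\Delta\times I$ be a block. Then there are a homeomorphism $h$ of $X$ supported in $\Delta\times I$, a ramp $g$ over $I$, and a dense open set $G\subset\R$ such that
\begin{itemize}
\item[a)] $gh^{-1}$ is of class $C^{3,\alpha}$ for every $0<\alpha<1$;
\item[b)] $h^*\Sigma$ is split over $G$;
\item[c)] $g$ is constant near every point of $\{x_0\}\times G$.
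\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the models.}
Let $P_1=\Delta\times I$. Given $P_j=\Delta_j\times I_j$, choose a closed Euclidean ball $\B_j\subset\inte P_j$ centered on the line $\{x_0\}\times\R$. Choose a block $P_{j+1}$ inside the concentric ball of half the radius, with $\Delta_{j+1}\subset\inte\Delta_j^7$ and $\diam\Delta_{j+1}\le1/j$. Write $\rho_j,\gamma_j,\tg_j$ for the data of $P_j$.

Let $R_j$ be a diffeomorphism supported in $\B_j$ that acts on the half ball as the homothety with ratio $\frac12$. For every $q\ge1$, the inclusion $P_{j+1}\subset P_j$ and $H=R_j^q$ form a refinement of $P_j$ by one copy of $P_{j+1}$. Indeed, its function
$$
\tg_{*}=(1-\rho_j)\gamma_j+\rho_j\tg_{j+1}
$$
is smooth. We call this refinement a \emph{transition}. Note that its function $\tg_*$ does not depend on $q$.

Let $c_j$ be the constant of Lemma~\ref{L:wait} for $P_j$. Put
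$$
r_j=4-\frac1{j+1},\qquad A_j=2\langle R_j^{-1}\rangle,
$$
and choose an integer $d_j\ge1$ with $2^{d_j}\ge c_j$. Since $r_j<4$, we can fix $m_j\ge2$ so that
\begin{equation}
\label{gain}
m_j^{-4}\big(2c_jm_jA_j^{d_j}\big)^{r_j}\le\tfrac12 .
\end{equation}
Fix the waiting step of Lemma~\ref{L:wait} for $P_j$ with $m=m_j$. Let $\mu_j\ge1$ bound the $C^4$-norms on $P_j$ of three functions: $\tg_j$, the function $\tg_*H^{-1}$ of this waiting step, and the function $\tg_*$ of the transition.

\smallskip
\emph{Step 2: generations.}
The $n$-th generation consists of a model $P_j$, a number $\tau>0$, a homeomorphism $h_n$, a ramp $g_n$ over $I$, and finitely many embeddings $\iota_\omega:P_j\to X$. The $\iota_\omega$ are compositions of embeddings from refinements, and their images lie over disjoint intervals. We require that
$$
\phi_\omega:=h_n\iota_\omega\ \text{ is a smooth embedding},\qquad g_n\iota_\omega=b_\omega+\tau\gamma_j\ \text{ on }P_j
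$$
for some constants $b_\omega$. We start with $P_1$, $\tau=1$, $h_0=\id$, $g_0=\gamma_1$, and the identity as the only embedding.

A refinement of $P_j$ by $N$ copies of a model produces the next generation. On each set $\iota_\omega(P_j)$ put
$$
h_{n+1}=\phi_\omega H\iota_\omega^{-1},\qquad g_{n+1}=b_\omega+\tau\gamma_*\iota_\omega^{-1},
$$
and keep $h_n$ and $g_n$ elsewhere. The new embeddings are $\iota_\omega\iota_i$, the new smooth embeddings are $\phi_\omega\phi_i$, and $\tau$ is replaced by $\tau/N$.

Define
$$
u_n=\Big(g_n+\tau\sum_\omega(\tg_j-\gamma_j)\iota_\omega^{-1}\Big)h_n^{-1}.
$$
Then $u_0=\tg_1$ and $|u_n-g_nh_n^{-1}|\le\tau$. Moreover
\begin{equation}
\label{incr}
u_{n+1}-u_n=\tau\sum_\omega\big(\tg_*H^{-1}-\tg_j\big)\phi_\omega^{-1}.
\end{equation}
By (R3), the terms of this sum are smooth and compactly supported in the disjoint open sets $\phi_\omega(\inte P_j)$.

\smallskip
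\emph{Step 3: the schedule.}
Stage $j$ consists of $s_j\ge1$ waiting steps for $P_j$, followed by one transition to $P_{j+1}$. At the start of the stage, let $\tau$ be the current number, and let $L$ and $\Lambda$ bound all $\langle\phi_\omega^{-1}\rangle$ and all $\|D\phi_\omega\|_\infty$, respectively. By \eqref{chain}, after $s$ waiting steps these three quantities can be taken to be
$$
\tau m_j^{-4s},\qquad L(2c_jm_j)^s,\qquad\Lambda c_j^s .
$$
Fix $q_0\ge1$ with $2^{-q_0}\Lambda\diam\B_j\le1/j$, and perform the transition with $q=q_0+d_js$. The set $R_j^q(P_{j+1})$ lies in a ball of diameter at most $2^{-q}\diam\B_j$ contained in $\inte P_j$. So the new smooth embeddings have images of diameter at most $1/j$.

The first two quantities become
$$
\tau'=\tau m_j^{-4s},\qquad L'=L(2c_jm_j)^sA_j^q ,
$$
and \eqref{gain} gives $\tau'(L')^{r_j}\le2^{-s}\tau(LA_j^{q_0})^{r_j}$. We choose $s=s_j$ so large that
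\begin{equation}
\label{small}
\tau'(L')^{r_j}\le\frac{2^{-j}}{\mu_j+\mu_{j+1}} .
\end{equation}

\smallskip
\emph{Step 4: convergence.}
The mappings $\kappa$ used up to stage $j$ are the identity on $\Delta_{j+1}$. Each waiting step shortens the intervals by a factor of at least two. Hence the diameters of the sets $\iota_\omega(P_j)$ tend to zero as $n\to\infty$. By Step 3, so do the diameters of the sets $\phi_\omega(P_j)$.

Each later homeomorphism $h_{n'}$ maps $\iota_\omega(P_j)$ onto $\phi_\omega(P_j)$, and agrees with $h_n$ outside these sets. So $h_n$ and $h_n^{-1}$ converge uniformly, and $h=\lim h_n$ is a homeomorphism supported in $P_1$. Since $\tau\to0$, the functions $g_n$ converge uniformly to a ramp $g$, and $u_n\to gh^{-1}$.

We now estimate the increments \eqref{incr} by means of \eqref{chain} and \eqref{interp}. In the transition of stage $j$, both $\langle\phi_\omega^{-1}\rangle$ and $\langle R_j^{-q}\phi_\omega^{-1}\rangle$ are at most $L'$. By \eqref{small}, this increment satisfies
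$$
\|u_{n+1}-u_n\|_{r_j}\le C\mu_j\tau'(L')^{r_j}\le C2^{-j}.
$$
Since $r_j\le r_{j+1}$, inequality \eqref{gain} shows that each waiting step of stage $j+1$ multiplies $\tau L^{r_j}$ by at most $\frac12$. So the increments of these steps satisfy
$$
\sum\|u_{n+1}-u_n\|_{r_j}\le C\mu_{j+1}\tau'(L')^{r_j}\sum_{s\ge0}2^{-s}\le C2^{1-j}.
$$
As $r_j\to4$, the series of increments converges in $\|\cdot\|_r$ for every $3<r<4$. Its terms are supported in the compact set $P_1$, and $u_0$ is smooth. This proves a).

Finally, let $\mathcal I_n$ be the union of the intervals of the $n$-th generation. Over $\R\setminus\mathcal I_n$ we have $h=h_n$ and $g=g_n$. By (R2) and induction, $h_n^*\Sigma$ is split over the complement of a finite set $F_n$. By the definition of $\gamma_*$ and induction, near the line $\{x_0\}\times\R$ the ramp $g_n$ depends on $t$ alone and is locally constant for $t\notin\mathcal I_n$. So b) and c) hold for
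$$
G=\bigcup_n\ \R\setminus(\mathcal I_n\cup F_n).
$$
This set is open. It is dense because the lengths of the components of $\mathcal I_n$ tend to zero.
\end{proof}

\section{Proof of Theorem~\ref{T3}}
\label{S:proof}

A single ramp is not strictly increasing in $t$. We obtain a bundle projection by adding ramps over a dense family of intervals.

We may assume that $W$ is connected. Then $p$ is a bundle projection with connected fibre $M$, followed by a smooth finite covering of $\Sph^1$. So we may also assume that the fibre is connected. Write $\Sph^1=\R/\Z$, and identify $W$ with a quotient of $M\times[0,1]$ in which the two ends are glued by a homeomorphism and $p(x,t)=t$. Let $\Sigma$ be the induced smoothing of $M\times(0,1)$. All homeomorphisms of $M\times[0,1]$ below fix both ends pointwise, so they descend to $W$.

Let $\eps>0$, and let $x_0$ and $\A$ be given by Proposition~\ref{P:cores}. By Lemma~\ref{L:KS}~a) and Remark~\ref{R:ext}, there is a homeomorphism $h_0$, within $\eps$ of the identity, such that $h_0^*\Sigma$ is split over $G_0=(0,1)$.

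Fix an integer $n>1/\eps$. Let $J_1,J_2,\dots$ be open intervals that form a basis of the topology of $(0,1)$, with $J_k=(\frac{k-1}n,\frac kn)$ for $k\le n$. We construct homeomorphisms $h_k$, ramps $g_k$ over intervals $I_k\subset J_k$, and dense open sets $G_k\subset(0,1)$ such that
\begin{itemize}
\item $h_k^*\Sigma$ is split over $G_k$;
\item $g_1,\dots,g_k$ are constant near every point of $\{x_0\}\times G_k$;
\item $u_k=g_kh_k^{-1}$ is of class $C^{3,\alpha}$ for every $\alpha<1$.
\end{itemize}

Suppose that this has been done up to $k-1$. Choose an open interval $J\subset J_k\cap G_{k-1}$ and a block $\Delta\times I_k$ with $I_k\subset J$. Take the block so small that $g_1,\dots,g_{k-1}$ are constant on it, and that both the block and its image under $h_{k-1}$ have diameter less than $2^{-k}\eps$.

Identify $J$ with $\R$ by an increasing diffeomorphism, and apply Proposition~\ref{P:ramp} to $h_{k-1}^*\Sigma$ on $M\times J$. We obtain a homeomorphism $h'$, a ramp $g_k$, and a dense open set $G'\subset J$. Extend $h'$ by the identity and $g_k$ by constants, and put
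$$
h_k=h_{k-1}h',\qquad G_k=G'\cup(G_{k-1}\setminus I_k).
$$
The three conditions hold for these choices.

By the diameter bounds, $h_k$ and $h_k^{-1}$ converge uniformly. So $h=\lim h_k$ is a homeomorphism within $2\eps$ of the identity. Each later modification is supported in a set on which $g_k$ is constant. Hence
$$
g_kh^{-1}=u_k\quad\text{for every }k .
$$
The function $u_k$ is constant near each end of $M\times[0,1]$, so $du_k$ is a $1$-form on $W$ of class $C^{2,\alpha}$ for every $\alpha<1$.

Let $\eps_k=1$ for $k\le n$. For $k>n$ choose $0<\eps_k\le2^{-k}$ with
$$
\eps_k\|du_k\|_{C^{2,1-1/k}(W)}\le2^{-k}.
$$
Put
$$
\varphi=\frac1T\sum_k\eps_kg_k,\qquad T=\sum_k\eps_k\in[n,n+1].
$$
This function is continuous, and it equals $0$ for $t=0$ and $1$ for $t=1$. It is strictly increasing in $t$, because every interval contains some $I_k$. Therefore
$$
F(x,t)=(x,\varphi(x,t))
$$
is a homeomorphism that fixes both ends. For $\frac{k-1}n\le t\le\frac kn$ we have $k-1\le T\varphi\le k+1$, so $|\varphi(x,t)-t|\le2/n<2\eps$.

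The homeomorphism $\Psi=Fh^{-1}$ of $W$ is thus as close to the identity as we wish, and
$$
p\circ\Psi=\frac1T\sum_k\eps_ku_k\pmod1 .
$$
The series $\sum_k\eps_k\,du_k$ converges in $C^{2,\alpha}(W)$ for every $\alpha<1$. Hence $p\circ\Psi$ is of class $C^{3,\alpha}$ for every $\alpha<1$.
\hfill$\Box$

\begin{proof}[Proof of Corollary~\ref{C4}]
Part a) follows from Theorem~\ref{T1} and from Theorem~\ref{T3} applied to the projection $M\times\Sph^1\to\Sph^1$. The same application gives the first assertion of b).

For the second assertion, let $W=(E_8\#E_8)\times\Sph^1$, and consider any bundle projection $W\to\Sph^1$. Since $\pi_1(W)=\Z$, each component of the fibre is homotopy equivalent to the universal cover of $W$, and hence to $E_8\#E_8$. By Theorem~\ref{T1}, the fibre is not smoothable. By Theorem~\ref{T2}, the projection is not of class $C^{4,1}$.
\end{proof}

\end{document}
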